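# One can hear a polynomial potential, up to a Darboux transformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the pairs of Schrödinger operators with polynomial potentials of degree at least three that have the same spectrum. The potentials may be complex, and all decaying boundary conditions are allowed. On the real line, a real confining polynomial is determined by its spectrum up to translation, reflection and the exchange of the supersymmetric partners $W^2\pm W'+c$. Any positive proportion of the eigenvalues suffices. We also determine all polynomial oscillators with infinitely many real eigenvalues. Earlier theorems of Shin require a coprimality condition that always fails on the real line.

## 1. Introduction

### The problem

Let $V\in\mathbb C[x]$ have degree $m\ge3$, and consider
$$Hy:=-y''+V(x)y=Ey. \tag{1}$$
Put $n=m+2$ and choose $b$ such that $b^n$ is the leading coefficient of $V$. The Stokes sectors are
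$$S_k=\{x:\ |\arg(bx)-2\pi k/n|<\pi/n\},\qquad k\in\mathbb Z/n.$$

An *oscillator* $\mathcal O$ consists of $V$ and an unordered pair of distinct, non-adjacent Stokes sectors. For a suitable $b$, the pair is $\{S_0,S_{\ell+1}\}$ with $1\le\ell\le m/2$. We call $\ell$ the *type*. If $m$ is even and the leading coefficient is positive, the usual problem in $L^2(\mathbb R)$ has type $m/2$.

The *spectrum* consists of those $E$ for which a nonzero solution of (1) decays in both sectors. We list it as $E_0,E_1,\dots$ by nondecreasing modulus. Multiplicities are the orders of vanishing of the spectral determinant (§2).

The inverse problem asks to what extent the spectrum determines $\mathcal O$.

### Previous results

For general smooth potentials, one spectrum is far from sufficient [MT]. Semiclassical uniqueness theorems such as [GU] use the spectra for all small values of Planck's constant.

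For polynomials and a single spectrum, the best results I know are due to Shin [Sh1]. He fixes the leading term and the sectors and assumes $\gcd(m,\ell)=1$. He then proves:

- The spectrum determines $V$ up to translation.
- In his normalization, there are infinitely many real eigenvalues if and only if a translate of $V$ is *PT-symmetric*, meaning $\overline{V(-\bar x)}=V(x)$.

He also solved the half-line problem [Sh4]. His proofs read the coefficients of $V$ from the first terms of the eigenvalue asymptotics. The term that would give the coefficient of $x^{m-j}$ carries a factor $\sin((j-1)\ell\pi/m)$. On the real line this vanishes for every odd $j$, and the reconstruction theorem of [Sh3] assumes the corresponding coefficients are known. Thus the cases $\gcd(m,\ell)>1$ were left open, including the self-adjoint problem on $\mathbb R$.

There are three known sources of spectral coincidences.

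1. Two oscillators are *equivalent* if a map $x\mapsto\pm x+x_0$ carries one to the other. Translations act trivially on sectors.

2. Two oscillators are *Darboux partners* if they have the same sectors and their potentials are
$$W^2+rW'+c,\qquad W^2-rW'+c. \tag{2}$$
Here $W$ is a polynomial and $c\in\mathbb C$. Either $r=1$ and $\deg W\ge2$, or $r\ge2$ is an integer and $\deg W=2$. The latter case is the quasi-exactly solvable quartic [BB, EG].

3. The *Buslaev–Grecchi pair* with parameter $a$ consists of
$$-x^4+ax^2\ \text{ on the rays }\arg x=-\tfrac\pi6,-\tfrac{5\pi}6,\qquad\quad (2x^2-a/2)^2-2x\ \text{ on }\mathbb R. \tag{3}$$
These have types 1 and 2. They have the same eigenvalues for $a>0$ ([BG]; see [JM] for this form).

A *rescaling* replaces $V$ by $u^2V(ux)+c$ and each sector $S$ by $u^{-1}S$, where $u\neq0$. It changes the spectrum by $E\mapsto u^2E+c$.

### New results

We prove that this list is complete. Tildes always refer to a second oscillator.

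**Theorem 1 (the real line).** *Let $V,\tilde V$ be real polynomials of even degrees at least 4, with positive leading coefficients. Suppose that the set of $p$ for which $E_p$ is an eigenvalue of $\tilde H$ in $L^2(\mathbb R)$ has positive upper density. Then, after composing $\tilde V$ with an isometry of $\mathbb R$, either $\tilde V=V$, or*
$$V=W^2+W'+c,\qquad \tilde V=W^2-W'+c$$
*with $W\in\mathbb R[x]$ and $c\in\mathbb R$. Such a pair is isospectral if and only if $\deg W$ is even.*

In particular, if $m=4$ or $m\equiv2\pmod 4$, the spectrum determines $V$ up to isometry. In the other degrees, an isospectral class contains at most two potentials up to isometry. An example with two is $(x^4+x)^2\pm(4x^3+1)$.

**Theorem 2 (rigidity).** *For two oscillators, each of the following conditions implies that the degrees are equal. If the types are equal, the conditions are equivalent.*

1. *The set of $p$ for which $E_p$ lies in the spectrum of $\tilde{\mathcal O}$ has positive upper density.*
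2. *There are $s\in\mathbb Z$ and an infinite set of indices $p$ along which $E_p-\tilde E_{p+s}=O(p^{-M})$ for every $M$.*
3. *The spectra agree outside a finite set.*
4. *$\tilde{\mathcal O}$ is equivalent to $\mathcal O$ or to a Darboux partner of $\mathcal O$.*

*If the types differ, condition 1 forces $m\in\{4,6\}$ and $\{\ell,\tilde\ell\}=\{1,m/2\}$, while condition 2 or 3 forces $m=4$.*

**Theorem 3 (all isospectral pairs).** *Two oscillators have the same spectrum, with multiplicities, if and only if, up to equivalence, they are*

- *equal, or*
- *Darboux partners of even type, or*
- *a common rescaling of a pair (3) with $a\in\mathbb C$.*

The review [BH] remarks that the derivation of (3) does not extend to other powers. Theorem 3 shows that among polynomial oscillators, no other degree admits an isospectral pair of different types.

Let $\bar{\mathcal O}$ have potential $\bar V(x)=\overline{V(\bar x)}$ and the conjugate sectors.

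**Theorem 4 (real eigenvalues).** *An oscillator $\mathcal O$ has infinitely many real eigenvalues if and only if $\bar{\mathcal O}$ is equivalent to $\mathcal O$ or to a Darboux partner of $\mathcal O$. The second alternative requires even type. In both cases all but finitely many eigenvalues are real.*

*For the problem on $\mathbb R$, with even degree and positive leading coefficient, this holds if and only if some complex translate of $V$ is*

- *real, or*
- *PT-symmetric, or*
- *of the form $W^2+W'+c$, with $c$ real and $W$ a PT-symmetric polynomial of even degree.*

The last case is needed. The choice $W=x^4+ix$ gives $x^8+2ix^5+4x^3-x^2+i$, which has no real or PT-symmetric translate.

### Method

The plan comes from Klimeš, Mardešić, Radunović and Resman [KMRR]. They recover the Fatou coordinate of a parabolic germ from one orbit. They then read its analytic invariants from the singularities of the analytic continuation of a function built from that orbit.

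We treat the spectrum as an orbit $E_p\mapsto E_{p+1}$. Its Fatou coordinate is an analytic function $N$ with $N(E_p)=p$, and the orbit determines $N$ (§3). The singularities of the continuation of $N$ are the spectra of two *other* boundary problems for the same potential. Repeating this recovers the Stokes data (§4), and then the potential (§5). No Borel transform is needed for this, because $e^{-2\pi iN}$ is entire.

That entire function is a Y-function of the ODE/IM correspondence. The functional relation (5) below and its role in exact quantization are well known [Vo, DT, Su, IMS].

## 2. Quoted results

Put $\rho=n/(2m)\in(\frac12,\frac56]$ and $s_j=\sin(\pi j/m)$. Write $[u,v]=uv'-u'v$.

Asymptotics "on a sector" hold at infinity, uniformly on closed subsectors. For entire functions of $E$, we write $f\propto g$ if $f/g$ is a nonzero constant. We write $f\approx g$ if they have the same zeros, with multiplicities, outside a bounded set.

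**Fact A** (Sibuya [Si]; summarized in [Sh1, §3]). Let $b=1$ and $V=x^m+\sum_{j\ge1}a_jx^{m-j}$. For each $k\in\mathbb Z$, equation (1) has a solution $y_k$, entire in $x$, $E$ and the $a_j$, such that on $|\arg x-2\pi k/n|<3\pi/n$
$$y_k\sim\kappa_kx^{\nu_k}e^{-(-1)^kF(x)},\qquad y_k'/y_k\sim-(-1)^kx^{m/2}. \tag{4}$$
Here $F$ is the sum of the positive powers in the expansion of $\int\sqrt V\,dx$. It depends only on the $a_j$ with $j<n/2$. The numbers $\kappa_k\ne0$, $\nu_k$ and $[y_k,y_{k+1}]\ne0$ are independent of $E$. As functions of $E$, both $y_k(0)$ and $y_k'(0)$ have order $\rho$.

Rescaling gives solutions $y_k$ for any $b$. Multiplying them by constants, we arrange that $[y_k,y_{k+1}]=1$ for all $k$. Note that $y_{k+n}$ is a multiple of $y_k$ by a constant independent of $E$.

Define
$$T_k^\ell=[y_k,y_{k+\ell+1}]\quad(0\le\ell\le m),\qquad Y_k^\ell=T_{k+1}^{\ell-1}\,T_k^{\ell+1}\quad(1\le\ell\le m-1).$$
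The functions $T_k^0$ and $T_k^m$ are nonzero constants. For $1\le\ell\le m-1$, the function $T_k^\ell$ is the *spectral determinant* of $\{S_k,S_{k+\ell+1}\}$. We call it *central* if $\ell=m/2$. The Plücker identity gives
$$T_k^\ell\,T_{k+1}^\ell=1+Y_k^\ell. \tag{5}$$
Our normalization also gives $Y_{k+n}^\ell=Y_k^\ell$. Since $\rho<1$, a determinant is fixed by its zeros up to a constant factor.

**Fact B** (Shin [Sh1, Theorem 1.1 and §2], after rotating and scaling $x$). For $1\le\ell\le m-1$, the zeros $E_p$ of $T_k^\ell$ satisfy $|E_p|<|E_{p+1}|$ for large $p$. In particular, large zeros are simple. Moreover,
$$E_p\sim e^{i\theta}(p/d)^{1/\rho},\qquad d=\beta_m|b|^{-2\rho}s_\ell,\qquad \theta=\pi+2\arg b-\frac{2\pi(2k+\ell+1)}n, \tag{6}$$
where $\beta_m>0$ depends only on $m$.

We call $d=d(T_k^\ell)$ the *density* and $\theta$ the *direction*. Constants have density zero.

**Fact C** (Shin [Sh2, Theorem 1 and §4]). Let $b=1$ and $a_1=0$. The zeros of $T_0^1$ satisfy
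$$p=\sum_{0\le j<n/2}c_j(a)\,(e^{-i\theta}E_p)^{\rho-j/m}+O(1).$$
For $j\ge2$, the coefficient $c_j(a)$ is a nonzero constant times $a_j$, plus a polynomial in $a_2,\dots,a_{j-1}$.

**Fact D** (Lindelöf–Valiron; see [Le, Chapters I–II]). Let $f$ be entire of order at most $\rho<1$. Suppose the arguments of its zeros tend to $\theta_*$, and the number of zeros in $|E|\le R$ is asymptotic to $\Delta R^\rho$. Then $f$ has finite type, and on $\theta_*<\arg E<\theta_*+2\pi$,
$$\log f(E)=\frac{\pi\Delta}{\sin\pi\rho}\big(e^{-i(\theta_*+\pi)}E\big)^\rho+o(|E|^\rho).$$
Its indicator $h_f(\vartheta)=\limsup_{R\to\infty}R^{-\rho}\log|f(Re^{i\vartheta})|$ is continuous. Uniformly in $\vartheta$, we have $\log|f(Re^{i\vartheta})|\le(h_f(\vartheta)+o(1))R^\rho$.

**Fact E** (Ramis–Sibuya and Watson; see [LR]). Suppose finitely many sectors cover a punctured disc around $\zeta=0$. Suppose each carries a bounded holomorphic function, and the differences on overlaps are $O(e^{-c|\zeta|^{-n}})$ with $c>0$. Then these functions have an asymptotic power series in $\zeta$ of Gevrey order $1/n$. This means that on closed subsectors, the remainder after $M$ terms is at most $C^{M+1}\Gamma(1+M/n)|\zeta|^M$.

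A function whose expansion in this sense is zero on a sector of opening greater than $\pi/n$ vanishes identically.

## 3. The Fatou coordinate of a spectrum

Fix a determinant $T=T_k^\ell$, with zeros $E_p$, density $d$ and direction $\theta$. Put $Y=Y_k^\ell$ and
$$\Omega=\{\theta-\tfrac{2\pi}n<\arg E<\theta+2\pi-\tfrac{2\pi}n\},\qquad t=(e^{-i\theta}E)^\rho.$$
In the variable $t$, this is the sector $-\pi/m<\arg t<\pi+\pi/m$. Its opening exceeds $\pi$.

**Lemma 5.** *There is a branch $N=-\frac1{2\pi i}\log(-Y)$ with $N=d\,t+o(t)$ on $\Omega$ and $N(E_p)=p$ for large $p$. It has a holomorphic inverse $\mathcal E(w)\sim e^{i\theta}(w/d)^{1/\rho}$ on $-\pi/m<\arg w<\pi+\pi/m$.*

*Proof.* By (6), each nonconstant factor of $Y$ has direction $\theta-2\pi/n$. The densities of the factors add up to $2d\cos(\pi/m)$, because $s_{\ell-1}+s_{\ell+1}=2s_\ell\cos(\pi/m)$. Also $\sin\pi\rho=\cos(\pi/m)$ and $\rho(\pi-2\pi/n)=\pi/2$. Fact D therefore gives
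$$\log Y=-2\pi i\,d\,t+o(t)\quad\text{on }\Omega. \tag{7}$$

Let $w$ be large in a closed subsector. By Rouché's theorem, the equation $N=w$ has exactly one solution $t(w)$ in the disc $|t-w/d|<\epsilon|w|$, for small fixed $\epsilon$. This solution is holomorphic in $w$, and $t(w)\sim w/d$. Cauchy's estimates give $t'(w)\to1/d$.

The direction of $T_{k+1}^\ell$ differs from $\theta$. So by (5), the large points near the direction $\theta$ where $N$ is an integer are exactly the zeros of $T$. These are the points $\mathcal E(q)$ for large integers $q$, and their moduli increase with $q$. Thus $N(E_p)-p$ is eventually a constant integer. We choose the branch that makes it zero. ∎

Say that $T$ *overlaps* $\tilde T$ if $\{p:\tilde T(E_p)=0\}$ has positive upper density. For equal degrees, this relation is symmetric by (6).

**Lemma 6.** *Suppose $T=T_k^\ell$ overlaps $\tilde T=\tilde T_{\tilde k}^{\tilde\ell}$. Then the degrees and the directions are equal, and $\alpha:=\tilde d/d\in\{\frac12,1,2\}$.*

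*(a) If $\alpha=1$, then $Y_{k+j}^\ell=\tilde Y_{\tilde k+j}^{\tilde\ell}$ and $T_{k+j}^\ell\approx\tilde T_{\tilde k+j}^{\tilde\ell}$ for every $j\in\mathbb Z$.*

*(b) If $\alpha=2$, then $\tilde T$ is central, and each of the two factors of $\tilde Y$ is $\approx Y$. The symmetric statement holds if $\alpha=\frac12$.*

*Proof.* There are infinitely many common zeros, so the directions agree. Let $P=\{p:\tilde T(E_p)=0\}$ and $\phi=\tilde N\circ\mathcal E$. Then $\phi(p)\in\mathbb Z$ for large $p\in P$. On a narrow sector around the positive axis,
$$\phi(w)\sim Cw^\sigma,\qquad C>0,\quad \sigma=\tilde\rho/\rho<2.$$

*The degrees agree.* Since $P$ has positive upper density, there are fixed $0<h<h'$ with $p,p+h,p+h'\in P$ for infinitely many $p$. The second divided difference of $\phi$ at such a triple lies in $\frac1{hh'(h'-h)}\mathbb Z$. If $\sigma\ne1$, Cauchy's estimates show that it is asymptotic to $\frac12C\sigma(\sigma-1)p^{\sigma-2}$. It is then nonzero and tends to zero, which is impossible. Hence $m=\tilde m$.

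*The function $\phi$ is affine.* Now $\Omega=\tilde\Omega$. Put $\gamma=\frac\pi2-\frac\pi{2m}$. For large $R$, the function $\phi$ is holomorphic in the half-plane $\operatorname{Re}(e^{-i\gamma}w)>R$. There $\phi'$ is bounded and tends to $\alpha$ at infinity.

There is an $h\ge1$ for which $P_h=\{p\in P:p+h\in P\}$ has positive upper density. Indeed, the elements of $P$ followed by a gap longer than $K$ have upper density at most $1/K$. The function
$$g(w)=\phi(w+h)-\phi(w)-\alpha h$$
is bounded in the half-plane and tends to zero. For large $p\in P_h$, the number $g(p)+\alpha h$ is an integer. Hence $\alpha h\in\mathbb Z$, and $g(p)=0$ for large $p\in P_h$.

Since $\cos\gamma>0$ and $\sum_{p\in P_h}1/p=\infty$, these zeros violate the Blaschke condition. So $g\equiv0$. Thus $\phi'$ is periodic with limit $\alpha$, and $\phi'\equiv\alpha$.

*Comparison of singularities.* We have shown that $\tilde N'=\alpha N'$. By analytic continuation,
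$$\tilde Y'/\tilde Y=\alpha\,Y'/Y\quad\text{on }\mathbb C.$$
Taking residues, $Y$ and $\tilde Y$ have the same zeros, with orders in the ratio $\alpha$. There are infinitely many zeros, and the large ones have order 1 or 2 by Fact B. So $\alpha\in\{\frac12,1,2\}$.

If $\alpha=1$, then $\tilde Y\propto Y$. Both equal $-1$ at a common zero of $T$ and $\tilde T$, so $\tilde Y=Y$. Separating the zeros in (5) by direction gives $T\approx\tilde T$ and $T_{k+1}^\ell\approx\tilde T_{\tilde k+1}^{\tilde\ell}$. The latter pair again overlaps with $\alpha=1$. Induction and periodicity prove (a).

If $\alpha=2$, the large zeros of $Y$ are simple and those of $\tilde Y$ are double. So both factors of $\tilde Y$ are $\approx Y$. Their densities agree, so $s_{\tilde\ell-1}=s_{\tilde\ell+1}$, which means $\tilde\ell=m/2$. ∎

## 4. From one spectrum to the Stokes data

**Proposition 7.** *Suppose the determinants $T_0^\ell$ and $\tilde T_0^{\tilde\ell}$ of two oscillators of types $\ell,\tilde\ell$ overlap.*

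*(a) If $\ell=\tilde\ell$, then $\tilde b=\pm b$. After possibly replacing $\tilde b$ by $-\tilde b$ when $\ell=m/2$, we have $T_k^1\approx\tilde T_k^1$ and $Y_k^1=\tilde Y_k^1$ for all $k$.*

*(b) If $\ell\ne\tilde\ell$, then $\{\ell,\tilde\ell\}=\{1,m/2\}$ and $m\in\{4,6\}$. If the densities are also equal, then $m=4$.*

*Proof.* Write $T_-=T_1^{\ell-1}$ and $T_+=T_0^{\ell+1}$, so that $Y=T_-T_+$. By (6),
$$d(T_\pm)=d\Big(\cos\frac\pi m\pm\sin\frac\pi m\,\cot\frac{\pi\ell}m\Big). \tag{8}$$

**Case 1: $\alpha=1$ and $\ell\neq\tilde\ell$.** We may assume $\ell<\tilde\ell$. Lemma 6 gives $T_-T_+=\tilde T_-\tilde T_+$, and (8) gives
$$d(T_+)>d(\tilde T_+)\ge d(\tilde T_-).$$
Counting zeros in large discs shows that $T_+$ overlaps both $\tilde T_-$ and $\tilde T_+$. By Lemma 6, $T_+$ is central and $d(T_+)=2d(\tilde T_-)=2d(\tilde T_+)$. Hence $d(T_-)=0$, so $\ell=1$. Centrality of $T_+$ then gives $m=4$, and so $\tilde\ell=2$.

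**Case 2: $\alpha=1$ and $\ell=\tilde\ell$.** Equality of densities and directions in (6) gives $b^2=\tilde b^2$. If $\ell=1$, Lemma 6(a) finishes the proof. Let $\ell\ge2$. Again $T_-T_+=\tilde T_-\tilde T_+$. We claim that we can arrange $T_-\approx\tilde T_-$.

If $\ell<m/2$, then $d(T_+)=d(\tilde T_+)>d(\tilde T_-)$. So $T_+$ overlaps $\tilde T_+$. Lemma 6(a) gives $T_+\approx\tilde T_+$, and the claim follows.

If $\ell=m/2$, the four densities are equal, and $T_-$ overlaps at least one of $\tilde T_\pm$. So $T_-\approx\tilde T_-$ or $T_-\approx\tilde T_+$. Replacing $\tilde b$ by $-\tilde b$ shifts the labels by $n/2=\ell+1$. This preserves the oscillator and exchanges $\tilde T_-$ and $\tilde T_+$ up to constants. The claim follows.

Say that *row $j$ matches* if $T_k^j\approx\tilde T_k^j$ for all $k$. By Lemma 6(a), rows $\ell$ and $\ell-1$ match. Suppose rows $j+1$ and $j$ match, with $j\geq 1$. Lemma 6(a) gives
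$$T_{k+1}^{j-1}T_k^{j+1}=Y_k^j=\tilde Y_k^j=\tilde T_{k+1}^{j-1}\tilde T_k^{j+1},$$
so row $j-1$ matches. Descending to $j=1$ gives the conclusion of (a).

**Case 3: $\alpha\ne1$.** By symmetry, take $\alpha=2$. Then $\tilde\ell=m/2$ and $\tilde T_-\approx T_-T_+$. So $T_+$ overlaps $\tilde T_-$, and $d(T_+)\le d(\tilde T_-)$. Since $\tilde T_-$ is not central, Lemma 6 forces $T_+\approx\tilde T_-$. Hence $T_-$ has finitely many zeros, and $\ell=1$.

Now $T_+$ and $\tilde T_-$ belong to oscillators of types $2$ and $m/2-1$, and they overlap with equal densities. Either these types agree and $m=6$, or Case 1 gives $m=4$. ∎

## 5. From the Stokes data to the potential

Call $V$ *centered* if its coefficient of $x^{m-1}$ vanishes.

**Proposition 8.** *Let $V,\tilde V$ be centered of degree $m$, with $b=\tilde b=1$. Suppose $T_0^1\approx\tilde T_0^1$ and $Y_k^1=\tilde Y_k^1$ for all $k$. Then $V=\tilde V$, or $(V,\tilde V)$ is a pair (2).*

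*Proof.* **Step 1: a polynomial transformation for fixed $E$.** This step is the usual Liouville argument for equations with equal Stokes data. We have $E_p=\tilde E_{p+s}$ for some fixed $s$ and all large $p$. Fact C gives $a_j=\tilde a_j$ for $j<n/2$. Hence $F=\tilde F$.

Put $\tau_k=T_k^1$. Taking Wronskians with $y_k$ and $y_{k+1}$ shows that
$$y_k+y_{k+2}=\tau_ky_{k+1}.$$
By (5), $\tau_k\tau_{k+1}=\tilde\tau_k\tilde\tau_{k+1}$. Fix $E$ outside the countable set where some $\tau_k$ vanishes. Then $\tilde\tau_k=q^{(-1)^k}\tau_k$ for some $q\ne0$.

Set $z_k=\tilde y_k$ for even $k$ and $z_k=q\tilde y_k$ for odd $k$. Then $z_k+z_{k+2}=\tau_kz_{k+1}$. So a single linear isomorphism between the two solution spaces sends $y_k$ to $z_k$ for every $k$. It can be written uniquely as $y\mapsto Ay+By'$, where for every $k$
$$A=z_ky_{k+1}'-z_{k+1}y_k',\qquad B=y_kz_{k+1}-y_{k+1}z_k.$$
On $2\pi k/n\le\arg x\le2\pi(k+1)/n$, the exponentials in (4) cancel in each product. These sectors cover the plane. So the entire functions $A,B$ have polynomial growth, and are polynomials in $x$.

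**Step 2: an intertwining operator.** The map $y\mapsto Ay+By'$ sends all solutions of $Hy=Ey$ to solutions of $\tilde Hy=Ey$ if and only if
$$A''+2(V-E)B'+V'B=(\tilde V-V)A,\qquad 2A'+B''=(\tilde V-V)B. \tag{9}$$
By Step 1, there is an $M$ such that (9) has a nonzero solution in polynomials of degree at most $M$ for infinitely many $E$. This is a finite linear system with entries in $\mathbb C[E]$. Its minors of full column size vanish for infinitely many $E$, hence identically. So it has a nonzero solution $A,B\in\mathbb C[x,E]$. After removing common factors $E-c$, we may assume that
$$(A(\cdot,c),B(\cdot,c))\ne(0,0)\quad\text{for every }c\in\mathbb C. \tag{10}$$

Write $A=\sum A_j(x)E^j$ and $B=\sum B_j(x)E^j$, and define
$$L=\sum_j(A_j+B_j\partial)H^j,\qquad \partial=d/dx.$$
On solutions of (1), $Ly=Ay+By'$, so $L\ne0$. The differential operator $\tilde HL-LH$ kills these solutions for all $E$. They span an infinite-dimensional space, so $\tilde HL=LH$.

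Write $L=l_0\partial^r+l_1\partial^{r-1}+\cdots$ with $l_0\neq0$. Comparing coefficients of $\partial^{r+1}$ gives $l_0'=0$, so we take $l_0=1$. Comparing coefficients of $\partial^r$ gives
$$\tilde V=V+2l_1'. \tag{11}$$
If $r=0$, then $\tilde V=V$. Assume $r\ge1$.

**Step 3: the kernel of $L$.** The space $K=\ker L$ has dimension $r$, consists of entire functions, and is $H$-invariant. Let $u_0,u_1,\dots$ be a Jordan chain in $K$. Thus $(H-c)u_0=0$ and $(H-c)u_i=u_{i-1}$. Expanding $H^j$ around $c$ gives
$$0=Lu_i=\sum_{s=0}^i\frac1{s!}\Big(\partial_E^sA(x,c)\,u_{i-s}+\partial_E^sB(x,c)\,u_{i-s}'\Big). \tag{12}$$

For $i=0$, equations (10) and (12) show that $B(\cdot,c)\ne0$ and that $u_0'/u_0$ is rational. Hence $u_0=Qe^G$ with polynomials $Q,G$ and $G(0)=0$.

For $i\ge1$, the term $s=0$ in (12) equals $B(x,c)\,u_0\,(u_i/u_0)'$. By induction on $i$, the function $(u_i/u_0)'$ is rational. A meromorphic function on $\mathbb C$ with rational derivative is rational. So the entire function $u_ie^{-G}$ is a polynomial.

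Put $W=G'$. The equation for $u_0$ reads
$$V=W^2+W'+2WQ'/Q+Q''/Q+c.$$
Hence $m=2h$ with $h=\deg W\ge2$, the leading coefficient of $W$ is some $\varepsilon\in\{\pm1\}$, and
$$V-W^2=\varepsilon(h+2\deg Q)\,x^{h-1}+O(x^{h-2}).$$
The bound $\deg(V-W^2)<h$ determines $W$ up to sign. Since $h+2\deg Q>0$, the sign is determined too. So $G$ is the same for all Jordan chains, and $K=e^G\mathcal P$ for an $r$-dimensional space $\mathcal P$ of polynomials.

By Abel's formula, the Wronskian of $K$ has no zeros. So the Wronskian of $\mathcal P$ is constant. A basis of $\mathcal P$ with degrees $d_0<\dots<d_{r-1}$ has a Wronskian of degree $\sum(d_i-i)$. Thus $\mathcal P$ is the space $\mathcal P_{<r}$ of all polynomials of degree less than $r$. It follows that $L=(\partial-W)^r$. By (11), $\tilde V=V-2rW'$.

**Step 4: the possible orders.** The operator
$$e^{-G}He^G=-\partial^2-2W\partial+U,\qquad U=V-W^2-W', \tag{13}$$
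preserves $\mathcal P_{<r}$. We have $\deg U\le h-1$. Let $\mu$ be the coefficient of $x^{h-1}$ in $U$. The image of $x^j$ has coefficient $\mu-2\varepsilon j$ at $x^{j+h-1}$. Taking $j=r-1$ gives $\mu=2\varepsilon(r-1)$.

If $r=1$, then $U$, the image of $1$, is constant.

If $r\ge2$, the image of $x^{r-2}$ has degree exactly $r+h-3$. This is at most $r-1$, so $h=2$. Then $U-(r-1)W'$ is constant.

In both cases $V=W^2+rW'+\text{const}$, and $(V,\tilde V)$ is a pair (2). ∎

The converse is classical in substance. We include it to keep track of multiplicities.

**Lemma 9.** *For Darboux partners of even type, the spectral determinants are proportional. For odd type, one is a nonconstant polynomial times the other.*

*Proof.* Rescale so that $b=1$. Exchanging the partners if necessary, take $W$ monic, $V=W^2+rW'+c$, and $G'=W$. By (13), the space $K=e^G\mathcal P_{<r}$ is $H$-invariant. So $LH$ is right-divisible by $L=(\partial-W)^r$. Comparing the top coefficients gives $LH=\tilde HL$.

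For solutions $u,v$ of (1), we have $[Lu,Lv]=\chi(E)[u,v]$. Here $\chi$ is the determinant of the induced map on Cauchy data at $0$, so it is a polynomial. Its zeros are exactly the eigenvalues of $H|_K$, so it is nonconstant.

Since $Ly_k$ decays in $S_k$, we have $Ly_k=c_k(E)\tilde y_k$, and $c_kc_{k+1}=\chi$. For even $k$, equations (4) and (1) give $y_k^{(j)}\sim(-W)^jy_k$ in $S_k$. Hence $Ly_k\sim(-2W)^ry_k$. These asymptotics are independent of $E$, so $c_k$ is a nonzero constant. It follows that $c_k\propto\chi$ for odd $k$. The lemma now follows from
$$\chi\,T_0^\ell=c_0\,c_{\ell+1}\,\tilde T_0^\ell.\qquad∎$$

## 6. Agreement along a subsequence

**Proposition 10.** *For any two oscillators, condition 2 of Theorem 2 implies condition 3.*

*Proof.* **Step 1: Gevrey expansions.** Let $T$ be any determinant. We show that, on the plane slit along its direction, $T'/T$ has an expansion of Gevrey order $1/n$ in $\zeta=E^{-1/(2m)}$.

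Fix $\ell$ with $1\le \ell\le m-1$. By (6), we may represent the direction of $T_k^\ell$ by
$$\theta_k=\theta_0+k(2\pi-4\pi/n).$$
On $\Sigma_k=\{\theta_k<\arg E<\theta_k+2\pi\}$, put
$$f_k=(-1)^k\,(T_k^\ell)'/T_k^\ell.$$
We have $\theta_{k+2n}=\theta_k+4\pi m$ and $f_{k+2n}=f_k$. So these are $2n$ functions on sectors covering a punctured neighbourhood of $\zeta=0$. Only consecutive sectors meet. By Fact D and Cauchy's estimates, $f_k=O(|E|^{\rho-1})$ on $\Sigma_k$.

The overlap $\Sigma_k\cap\Sigma_{k+1}$ projects onto $\theta_k-4\pi/n<\arg E<\theta_k$. By (7) and continuity, the indicator of $Y_k^\ell$ is
$$2\pi d\,\sin\big(\rho(\vartheta-\theta_k)\big)\qquad\text{for }-\tfrac{2\pi}n\le\vartheta-\theta_k\le2\pi-\tfrac{2\pi}n.$$
Since $\pi/\rho=2\pi-4\pi/n$, this is negative in every direction of the overlap. So $Y_k^\ell$ and its derivative are $O(e^{-c|E|^\rho})$ on closed subsectors of the overlap. By (5),
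$$f_k-f_{k+1}=(-1)^k\frac{(Y_k^\ell)'}{1+Y_k^\ell}=O\big(e^{-c|\zeta|^{-n}}\big).$$
Fact E, applied to slightly smaller sectors, gives the expansion.

**Step 2: quasi-analyticity.** Condition 2 and (6) show that the two oscillators have the same degree, density and direction. Put $u=N-\tilde N+s$ on $\Omega$. Since $\tilde N'$ is bounded near the direction $\theta$, along the given indices
$$u(E_p)=\tilde N(\tilde E_{p+s})-\tilde N(E_p)=O(p^{-M})\quad\text{for every }M. \tag{14}$$

The derivative $u'$ is a linear combination of logarithmic derivatives of determinants whose slit plane is $\Omega$. By Step 1, it has a Gevrey expansion there.

If this expansion were nonzero, then $u'\sim CE^{-q}$ for some $C\ne0$ and some rational $q$. After integration, $u$ would be asymptotic to a nonzero multiple of $E^{1-q}$, of $\log E$, or of $1$. Each possibility contradicts (14).

So the expansion is zero. In the variable $\zeta$, the sector $\Omega$ has opening $\pi/m>\pi/n$. Fact E gives $u'\equiv0$, and (14) gives $u\equiv0$. Thus $Y=\tilde Y$, and (5) yields $T\approx\tilde T$. ∎

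## 7. Proofs of the theorems

**Proof of Theorem 2.** Condition 3 implies conditions 1 and 2, because large eigenvalues have distinct moduli. Condition 2 implies 3 by Proposition 10, and condition 4 implies 3 by Lemma 9. Equality of degrees follows from Lemma 6. The assertions about different types follow from Proposition 7(b).

It remains to show that condition 1 implies condition 4 when the types agree. Apply Proposition 7(a). If $\tilde b=-b$, reflect $\tilde{\mathcal O}$ together with its labelled sectors. This changes $\tilde b$ to $b$, preserves the $\tilde Y_k^1$, and changes the determinants only by constant factors. Now rescale both oscillators so that $b=1$, and center both by translations. Proposition 8 gives condition 4, since rescalings and translations preserve the form (2). ∎

**Proof of Theorem 3.** For equal types, the statement follows from Theorem 2 and Lemma 9. For different types, Theorem 2 leaves only $m=4$, say with $\ell=1$ and $\tilde\ell=2$.

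We first record an identity for this case. Suppose $Y_k^1=\tilde Y_k^2$ for all $k$, and put $R_k=T_k^1/\tilde T_k^2$. By (5), $R_kR_{k+1}=1$, so $R_3=1/R_0$. Since $n=6$, we have $\tilde T_3^2\propto\tilde T_0^2$. Therefore
$$R_0^2\propto T_0^1/T_3^1. \tag{15}$$
Up to a constant, $T_3^1$ is the determinant of $V(-x)$ for the sectors $\{S_0,S_2\}$.

Consider the pair (3). For $a>0$, the Buslaev–Grecchi theorem and Lemma 6(a) give $Y_k^1=\tilde Y_k^2$. Both sides are entire in $a$, so this holds for all $a\in\mathbb C$. The first potential is even, so $T_3^1\propto T_0^1$. By (15), $R_0$ is constant. Thus the pair is isospectral, with multiplicities, for every $a$.

Conversely, let $\mathcal O,\tilde{\mathcal O}$ be isospectral quartic oscillators of types 1 and 2. Then $R_0$ is constant. Lemma 6(a) and (15) give $T_3^1\propto T_0^1$. So $V(x)$ and $V(-x)$ are isospectral for the sectors $\{S_0,S_2\}$.

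These two oscillators have the same odd type, so they are equivalent. A reflection does not preserve $\{S_0,S_2\}$, so the equivalence is a translation. Hence a translate of $V$ is even. Therefore $\mathcal O$ is equivalent to a rescaling of the first member of (3), for some $a$.

The same rescaling of the second member is isospectral to $\tilde{\mathcal O}$ and has type 2. So these two are equal or Darboux partners, up to equivalence. But quartic Darboux partners of type 2 are equivalent: after a translation $W$ is even, and then $x\mapsto-x$ exchanges the potentials (2) and preserves the pair of sectors. ∎

**Proof of Theorem 1.** By Theorem 2 the degrees agree. So both types equal $m/2$, and condition 4 holds.

Center both potentials by real translations. A Darboux partner of a centered potential is centered. An equivalence between centered potentials must be $x\mapsto\pm x$. In (2), $W$ is, up to sign, the polynomial part of $\sqrt V$ at infinity. So $W$ and $c$ are real. For $m=4$, the partner is the mirror image, as just shown. For $m>4$, we have $r=1$.

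The last assertion follows from Lemma 9. Indeed, $\ell=\deg W$, and the zeros of the determinant are simple in the self-adjoint case. ∎

**Proof of Theorem 4.** The oscillator $\bar{\mathcal O}$ has the same type as $\mathcal O$, and its eigenvalues are $\bar E_p$. If infinitely many $E_p$ are real, condition 2 of Theorem 2 holds with $s=0$. This gives condition 4. The two spectra have equally many points, with multiplicity, in each disc centered at zero. So Lemma 9 excludes Darboux partners of odd type.

Conversely, condition 4 makes the spectrum invariant under conjugation outside a finite set. Large eigenvalues have distinct moduli, so they are real.

For the problem on $\mathbb R$, center $V$ by a complex translation. Equivalence of $\bar{\mathcal O}$ with $\mathcal O$ then means $\bar V(\pm x)=V(x)$. That is, $V$ is real or PT-symmetric. For $m=4$, the Darboux alternative adds nothing. For $m>4$, it says that
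$$V=W^2+W'+c,\qquad \bar V(\pm x)=W^2-W'+c,$$
where $W$ has even degree and real leading coefficient.

Put $W_*(x)=\bar W(\pm x)$. It has the same leading term as $W$, and
$$\bar V(\pm x)=W_*^2\pm W_*'+\bar c.$$
Taking polynomial parts of square roots gives $W_*=W$. The upper sign would give $2W'=c-\bar c$, which is impossible. With the lower sign, the condition says exactly that $W$ is PT-symmetric and $c$ is real. ∎
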